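# Multiple SLEs with many curves: a variational principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the global multiple SLE($\kappa$), $0<\kappa\le 6$, when the number $N$ of curves tends to infinity. The curves define a height function with values in the dual tree of their link pattern. We prove that it concentrates, at speed $N^2$, around the harmonic map into this tree. The curves thus follow the trajectories of a holomorphic quadratic differential. We also prove that the pure partition function equals $\exp(-\frac{\pi}{\kappa}\mathcal E+o(N^2))$, where $\mathcal E$ is the Dirichlet energy of the harmonic map. Both results are uniform over all link patterns. They give the large-$N$ asymptotics of link pattern probabilities in several critical lattice models.

## 1. Introduction

### 1.1. Background

A critical planar lattice model whose boundary condition changes at $2N$ points has $N$ chordal interfaces. These pair the points according to a random link pattern $\alpha$, and their scaling limits are described by multiple Schramm–Loewner evolutions [BBK05, Dub07, KL07]. Karrila [Kar19] showed how to identify the full collection of limiting curves from a single initial segment.

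For fixed $N$, the theory is by now well developed. The global multiple SLE with link pattern $\alpha$ exists and is unique [PW19, BPW21, Zha24, AHSY23, FLPW24, AMY25]. Its total mass, the pure partition function $\mathcal Z_\alpha$, gives the probability of $\alpha$ in several lattice models.

These descriptions use recursions over the curves, PDEs in $2N$ variables, or multiple contour integrals. When $N$ is large, they leave two basic questions unanswered. How unlikely is a given link pattern? Where do the curves go when it occurs?

The Coulomb gas heuristic [Nie84] suggests an answer. It treats interfaces as level lines of a height function, weighted by the exponential of its Dirichlet energy. A real-valued height function, however, records only an orientation of each boundary point, and so does not distinguish between the many link patterns compatible with these orientations. The natural height function of a single link pattern takes values in its dual tree.

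### 1.2. Contributions of this paper

We prove that the Coulomb gas heuristic is correct at leading order for this tree-valued height function. Let $u$ be the energy-minimizing map from the disc to the dual tree with the boundary values prescribed by $\alpha$, and let $\mathcal E$ be its energy. Theorem 4.1 states that
$$\log\mathcal Z_\alpha=-\frac{\pi}{\kappa}\,\mathcal E+o(N^2),$$
and that the height function deviates macroscopically from $u$ with probability at most $e^{-cN^2}$. In particular, the limit shape does not depend on $\kappa$. The link pattern is arbitrary, and the marked points only need to be separated on the scale $1/N$. The proof has three ingredients.

First, we compare the partition function of parallel curves with an explicit product, uniformly in the domain. This follows from a pair of sub- and supermartingales.

Second, for the upper bound, we condition on about $\sqrt N$ of the curves. Most of the relevant remaining curves then form parallel bundles, whose partition functions are controlled by extremal lengths. These extremal lengths add up to the energy of a competitor for $u$.

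Third, for the lower bound, we confine the bundles to disjoint regions determined by $u$. The conformal restriction anomaly caused by a confining wall is paid for by adding one auxiliary curve next to it.

We do not treat $\kappa\in(6,8)$ or the fluctuations around the limit shape. In the lattice applications, the mesh size tends to zero before $N$ tends to infinity.

### 1.3. Related work

The closest earlier result is the large deviation principle of Peltola and Wang [PWa24], in which $N$ is fixed and $\kappa\to0$. The limit $N\to\infty$ has been studied for the hull of simultaneously growing curves [dMS16, HK18], which is a different question from locating the curves of a given link pattern. The order $e^{-cN^2}$ for the probability of $N$ percolation crossings goes back to Aizenman [Aiz97], and Cardy [Car98] predicted the constant in long rectangles. We are not aware of earlier large-$N$ asymptotics for general link patterns.

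Our theorem is a continuum counterpart of the variational principle for domino tilings [CKP01]. A variational principle for discrete tree-valued height functions was proved in [MT20]. We use the theory of harmonic maps into trees from [GS92, KS93, Wol96]. The product in our first ingredient is modelled on the SLE($\kappa;\rho$) martingales [Dub05] and the $\kappa=4$ formulas of [PW19]. Its hypergeometric correction is the known two-curve partition function [BBK05, KL07].

### 1.4. Organization

Section 2 recalls the multiple SLE measures, and Section 3 introduces the deterministic objects. Section 4 states the main theorem and then proves it. Applications are given in Section 5. An interpolation lemma is postponed to Appendix A.

## 2. Multiple SLE measures

This section contains no new results. Throughout the paper,
$$\kappa\in(0,6],\qquad h=\frac{6-\kappa}{2\kappa}\ge0,\qquad \mathbf c=(3\kappa-8)h .$$

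### 2.1. The cascade construction

Let $\Lambda$ be a simply-connected domain whose boundary is analytic near the marked points. The Poisson kernel of a link $a=\{x,y\}$ is
$$H_\Lambda(a)=\frac{|\psi'(x)||\psi'(y)|}{|\psi(x)-\psi(y)|^{2}},$$
where $\psi:\Lambda\to\mathbb H$ is conformal. It is increasing in $\Lambda$. Let $\mathsf Q^\Lambda_a$ be $H_\Lambda(a)^h$ times the law of the chordal SLE($\kappa$) between $x$ and $y$.

For a link pattern $\beta$, the finite measure $\mathsf Q_\beta^\Lambda$ is defined recursively. Choose a link $a\in\beta$ and draw $\gamma_a$ from $\mathsf Q^\Lambda_a$. Then draw the other curves from the product of the corresponding measures in the components of $\Lambda\setminus\gamma_a$. The weight is zero if $\gamma_a$ separates the two endpoints of some link. We likewise set $H_{\Lambda\setminus\gamma}(b)^h=0$ if $\gamma$ separates the endpoints of $b$.

The resulting measure does not depend on the order in which the links are chosen. Its mass $\mathcal Z_\beta(\Lambda)$ is the pure partition function, and its normalization is the global multiple SLE. See [KL07, Law09, PW19, BPW21] for $\kappa\le4$ and [Wu20, Zha24, AHSY23, FLPW24] for $\kappa>4$.

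Let $\beta'\subset\beta$, and draw the curves of $\beta'$ first. Since $h\ge0$, monotonicity of the Poisson kernel gives
$$\text{the }\beta'\text{-marginal of }\mathsf Q_\beta^\Lambda\ \le\ \prod_{a\in\beta\setminus\beta'}H_\Lambda(a)^h\cdot\mathsf Q^\Lambda_{\beta'} .\tag{2.1}$$

### 2.2. Conformal restriction

Let $\xi$ be a cross cut of $\Lambda$, and let $\Omega$ be a component of $\Lambda\setminus\xi$ with both endpoints of $a$ on its boundary, away from $\bar\xi$. Map $\Omega$ to $\mathbb H$ so that the curve $\gamma$ runs from $0$ to $\infty$. Let $W$ be its driving function, with capacity $2t$.

Let $\psi_t:\mathbb H\to\mathbb H$ be the inclusion of $\Omega\setminus\gamma[0,t]$ into $\Lambda\setminus\gamma[0,t]$, written in uniformizing coordinates. On curves that avoid $\bar\xi$, we have [LSW03, Dub05, Law09]
$$\frac{d\mathsf Q_a^\Lambda}{d\mathsf Q_a^\Omega}=\exp\Big(-\frac{\mathbf c}{6}\int_0^\tau S\psi_t(W_t)\,dt\Big).\tag{2.2}$$
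Here $S$ is the Schwarzian derivative and $\tau\le\infty$ is the time when $\xi$ is swallowed.

## 3. Preliminaries

### 3.1. The dual tree and the height function

Fix $A\ge1$ and set $\delta=1/(AN)$. We consider $2N$ marked points on $\partial\mathbb D$ at mutual distances at least $2\delta$, and a link pattern $\alpha$ on them. The constants $C,c>0$ depend only on $A$ and may change from line to line.

Draw the links as disjoint chords. The *dual tree* $T$ has a vertex for each face and an edge of length one for each link. We identify links with edges and denote the distance in $T$ by $d$.

Given non-crossing curves with link pattern $\alpha$, each point $z$ off the curves lies on a definite side of every curve. These sides determine a vertex $U(z)\in T$. We call $U$ the *height function*.

The *boundary map* $\varphi:\partial\mathbb D\to T$ traverses the edge $a$ at constant speed on the arc of length $\delta$ centred at either endpoint of $a$. It is constant between these arcs. Thus $\varphi$ is $CN$-Lipschitz, and it lies within distance one of the boundary values of $U$.

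### 3.2. Harmonic maps

Fix a root of $T$. For a map $w$ into $T$, let $w_a(z)\in[0,1]$ be the length of the part of the edge $a$ that lies on the geodesic from the root to $w(z)$. Then $d(w,w')=\sum_a|w_a-w'_a|$.

Let $\mathcal W$ be the set of maps $w:\mathbb D\to T$ with coordinates in $W^{1,2}(\mathbb D)$ and trace $\varphi$. Their energy is
$$E(w)=\sum_{a\in\alpha}\int_{\mathbb D}|\nabla w_a|^2 .$$
At almost every point, at most one of the gradients $\nabla w_a$ is nonzero. Set $\mathcal E=\inf_{\mathcal W}E$. Contracting $\varphi$ to the root along geodesics gives a $CN$-Lipschitz map, so $\mathcal E\le CN^2$.

We use two facts from [KS93, Sections 2.2 and 2.4].

- There is a unique minimizer $u\in\mathcal W$, and $E(w)-\mathcal E\ge\frac12\int|\nabla d(w,u)|^2$ for all $w\in\mathcal W$. By the Poincaré inequality,
$$E(w)-\mathcal E\ \ge\ c\,\|d(w,u)\|^2,\tag{3.1}$$
where $\|\cdot\|$ is the norm of $L^2(\mathbb D)$.
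- On $\{|z|\le1-\varepsilon\}$, the map $u$ is Lipschitz with constant $C_\varepsilon\sqrt{\mathcal E}$, where $C_\varepsilon$ does not depend on $T$.

### 3.3. Chains

A *chain* in $\Lambda$ is a link pattern $a_i=\{x_i,y_i\}$, $1\le i\le k$, whose endpoints are in the cyclic order $x_1,\dots,x_k,y_k,\dots,y_1$. For $i<j$, define the cross-ratio
$$\chi_{ij}=\frac{|x_i-x_j||y_i-y_j|}{|x_i-y_j||y_i-x_j|}\in(0,1),$$
computed after mapping $\Lambda$ to $\mathbb H$. Set
$$G(\Lambda)=\prod_iH_\Lambda(a_i)^h\prod_{i<j}\chi_{ij}^{2/\kappa}.$$
We need two classical interpretations of this product.

**Extremal length.** For $k\ge2$, let $\ell$ be the extremal distance between the arcs $(x_1x_k)$ and $(y_ky_1)$. Then $\chi_{ij}\le\chi_{1k}\le16e^{-\pi\ell}$ [Ahl73, Chapter 4]. Hence
$$G(\Lambda)\le\prod_iH_\Lambda(a_i)^h\cdot\big(16e^{-\pi\ell}\big)^{k(k-1)/\kappa}.\tag{3.2}$$

**Reduced energy.** Write
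$$G(\Lambda)=e^{\mathcal M/\kappa}\prod_iH_\Lambda(a_i)^{h-1/\kappa},\qquad \mathcal M=\sum_i\log H_\Lambda(a_i)+2\sum_{i<j}\log\chi_{ij}.\tag{3.3}$$
Let $v$ be the bounded harmonic function whose boundary values are piecewise constant and increase by one across each link of the chain. In $\mathbb H$, the function $\pi v$ is a signed sum of the functions $\arg(z-x)$, up to a constant. Green's formula and conformal covariance then give
$$-\frac{\mathcal M}{\pi}=\lim_{\varepsilon\downarrow0}\Big(\int_{\Lambda\setminus\bigcup_xB(x,\varepsilon)}|\nabla v|^2-\frac{2k}{\pi}\log\frac1\varepsilon\Big).\tag{3.4}$$
By the Dirichlet principle, $v$ minimizes the right-hand side among functions with the same boundary values.

## 4. The variational principle

### 4.1. Statement of the theorem

We use the setup of Section 3.1. Write $\mathsf Q_\alpha=\mathsf Q_\alpha^{\mathbb D}$ and $\mathcal Z_\alpha=\mathcal Z_\alpha(\mathbb D)$, and let $\mathbb P_\alpha=\mathsf Q_\alpha/\mathcal Z_\alpha$ be the global multiple SLE.

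**Theorem 4.1.** *For every $A\ge1$, there are constants $C,c>0$ and $N_0$ such that the following hold for all $\kappa\in(0,6]$, all $N\ge N_0$, all marked points as in Section 3.1, and all link patterns $\alpha$.*

**A)** *The pure partition function satisfies*
$$\big|\kappa\log\mathcal Z_\alpha+\pi\mathcal E\big|\le CN^{11/6}\log N .$$

**B)** *For all $t\ge0$,*
$$\mathbb P_\alpha\big[\|d(U,u)\|^2\ge t\big]\le\exp\Big(-\frac{ct-CN^{11/6}\log N}{\kappa}\Big).$$

**C)** *For every $\varepsilon>0$, there are $c_\varepsilon>0$ and $N_\varepsilon$, depending only on $\varepsilon$ and $A$, such that for $N\ge N_\varepsilon$,*
$$\mathbb P_\alpha\Big[\sup_{|z|\le1-\varepsilon}d(U(z),u(z))\ge\varepsilon N\Big]\le e^{-c_\varepsilon N^2/\kappa}.$$

**Remarks.** The Hopf differential $q=-4\sum_a(\partial_zu_a)^2\,dz^2$ is holomorphic, $u$ is constant along its horizontal trajectories, and $\mathcal E=\int_{\mathbb D}|q|$; see [Wol96]. Part (C) is the sense in which the curves follow this foliation. Part (A) says that the free energy is $\pi/\kappa$ times the area of the flat metric $|q|$. We have not optimized the exponent $11/6$.

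The rest of this section is the proof of Theorem 4.1.

### 4.2. Two estimates on partition functions

**Proposition 4.2.** *Every chain $\beta$ of $k$ links, in any domain $\Lambda$, satisfies*
$$|\log\mathcal Z_\beta(\Lambda)-\log G(\Lambda)|\le Ck^2/\kappa,$$
*where $C$ is an absolute constant.*

*Proof.* We use induction on $k$; the two quantities agree for $k=1$. Map $\Lambda$ to $\mathbb H$ so that $a_1=\{0,\infty\}$ and $0<x_2<\dots<x_k<y_k<\dots<y_2$. Let $\gamma$ be the SLE($\kappa$) from $0$ to $\infty$, with Loewner maps $g_t$ and driving function $W$. Let $\tau\le\infty$ be its hitting time of $[x_2,\infty)$. For $i\ge2$ and $t<\tau$, set
$$X_i=g_t(x_i)-W_t,\quad Y_i=g_t(y_i)-W_t,\quad\theta_i=\frac{X_i}{Y_i},\quad b_i=\frac1{X_i}-\frac1{Y_i}.$$
Let $G_t$ be the product $G$ for the chain $a_2,\dots,a_k$ in $\mathbb H\setminus\gamma[0,t]$. The Loewner equation gives
$$d\log H(a_i)=-2b_i^2\,dt,\qquad d\log\chi_{ij}=-2b_ib_j\,dt,\tag{4.1}$$
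$$d\log\theta_i=\big(2-\tfrac\kappa2\big)\big(X_i^{-2}-Y_i^{-2}\big)dt-b_i\,dW_t .$$

For a positive function $f$ on $[0,1]$, smooth on $[0,1)$, set
$$M_t^f=G_t\prod_{i\ge2}\theta_i^{2/\kappa}f(\theta_i),\qquad r_i=-\frac{\theta_if'(\theta_i)}{f(\theta_i)},\qquad\nu=\frac4\kappa .$$
By Itô's formula, the drift of $M^f$ is $M^f$ times
$$\frac\kappa2\sum_i\frac{\theta_i(1-\theta_i)}{X_i^2}\,\frac{\mathcal Af(\theta_i)}{f(\theta_i)}+\kappa\sum_{i<j}b_ib_j\Big[\big(\tfrac\nu2-r_i\big)\big(\tfrac\nu2-r_j\big)-\tfrac{\nu^2}4\Big],\tag{4.2}$$
where
$$\mathcal Af=\theta(1-\theta)f''+2(\nu-\theta)f'+\nu(\nu-1)f .$$

We make two choices of $f$. For $f=1$, the second sum in (4.2) vanishes and the drift has the sign of $\nu-1$. The other choice is the solution of $\mathcal AF=0$ given by
$$F(\theta)={}_2F_1(\nu,1-\nu;2\nu;\theta)=\frac{\Gamma(2\nu)}{\Gamma(\nu)^2}\int_0^1\big[t(1-t)(1-\theta t)\big]^{\nu-1}dt .$$

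- If $\nu\ge1$, then $F$ is non-increasing and $2^{-\nu}\le F\le1$. The substitution $t\mapsto t/\theta$ shows that $\theta^\nu F(\theta)$ is increasing. Hence $0\le r_i\le\nu$, and (4.2) is non-positive.
- If $2/3\le\nu<1$, then $F$ is increasing and $1\le F\le C$. Hence $r_i\le0$, and (4.2) is non-negative.

Both $M^1$ and $M^F$ are bounded, since $h\ge0$ and $\chi_{ij},\theta_i\le1$. So one of them is a submartingale and the other is a supermartingale.

Now let $t\uparrow\tau$. If $\gamma(\tau)\in(x_2,y_2)$, then $\theta_2\to0$ and both processes tend to zero. In this case $\gamma$ separates the endpoints of $a_2$, and we set $G_\tau=0$. Otherwise, almost surely, either $\gamma$ swallows all the marked points at once, or $\tau=\infty$ and $\gamma$ is transient. In both cases all $\theta_i$ tend to one, and $G_t$ tends to its value $G_\tau$ in the component of $\mathbb H\setminus\gamma$ adjacent to the marked points.

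It follows that $\mathbb E[G_\tau]$ lies between $M_0^1$ and $M_0^F/F(1)^{k-1}$. Therefore
$$|\log\mathbb E[G_\tau]-\log M_0^1|\le Ck/\kappa .$$
Here $M_0^1=G/H(a_1)^h$. By the cascade construction, $\mathcal Z_\beta/H(a_1)^h$ is the expected partition function of $a_2,\dots,a_k$ in $\mathbb H\setminus\gamma$. The induction hypothesis compares the latter with $G_\tau$, which completes the proof. ∎

The next lemma shows that one extra link, which we call a *guard*, pays for confining curves behind a wall.

**Lemma 4.3.** *Let $\xi$ be a cross cut of $\Lambda$, and let $\Omega$ be a component of $\Lambda\setminus\xi$. Let $\beta\cup\{a_*\}$ be a link pattern on $\partial\Omega\setminus\bar\xi$. Assume that the arc of $\partial\Omega$ that joins the endpoints of $a_*$ through $\xi$ contains no endpoint of $\beta$. Then*
$$\mathsf Q_\beta^\Lambda(d\gamma)\ \ge\ \frac{H_{\Omega\setminus\gamma}(a_*)^h}{H_\Lambda(a_*)^h}\,\mathsf Q^\Omega_\beta(d\gamma).$$

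*Proof.* Suppose first that $\beta$ has one link, and use the coordinates of Section 2.2. Let $a_*=\{p,q\}$ with $0<p<q$, so that $\xi$ corresponds to a part of $[p,q]$. The right-hand side vanishes on curves that hit $[p,q]$, so consider the other curves.

By reflection, $\psi_t$ extends to a univalent map on $\hat{\mathbb C}\setminus[g_t(p),g_t(q)]$. Set
$$b=\frac1{g_t(p)-W_t}-\frac1{g_t(q)-W_t}.$$
The hyperbolic density of this slit sphere at $W_t$ is $b/4$, in the normalization where the unit disc has density $(1-|z|^2)^{-1}$. The Kraus–Nehari bound [Neh49] thus gives $|S\psi_t(W_t)|\le6(b/4)^2$. By the first identity in (4.1), the exponent in (2.2) has absolute value at most
$$\frac{|\mathbf c|}{16}\int_0^\tau b^2\,dt=\frac{|\mathbf c|}{32}\log\frac{H_\Omega(a_*)}{H_{\Omega\setminus\gamma}(a_*)} .$$
Since $|\mathbf c|\le10h$, we obtain
$$\mathsf Q_\beta^\Lambda\ge\big(H_{\Omega\setminus\gamma}(a_*)/H_\Omega(a_*)\big)^h\,\mathsf Q_\beta^\Omega .$$

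For general $\beta$, draw the curves one at a time. If the component in which a curve is drawn is adjacent to $\xi$, apply the previous inequality there. Otherwise, that component is the same in $\Lambda$ and in $\Omega$, and the curve does not change the Poisson kernel of $a_*$. The ratios telescope, and $H_\Omega(a_*)\le H_\Lambda(a_*)$. ∎

### 4.3. Decomposition of the tree

Set
$$m=\lceil\sqrt N\rceil,\qquad s=N^{-1/3}.$$
Call an edge *heavy* if at least $m$ edges lie beyond it as seen from the root, and *light* otherwise. The root and the heavy edges form a subtree $T'$. The projection $\Pi:T\to T'$ moves points by at most $m$, and every geodesic contains at most $2m$ light edges.

The tree $T'$ has at most $N/m$ leaves besides the root. We can therefore partition it into $O(m)$ paths, each directed away from the root, of length at most $m$, and with no branching of $T'$ at its interior vertices. We call these paths the *heavy chains*.

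Both bounds use the following lemma, proved in Appendix A. It turns approximate information about a map into a genuine competitor. The brackets $\langle\cdot\rangle$ denote averaging over an auxiliary random variable, and $\rho_i=(1+is)/(1+5s)$.

**Lemma 4.4.** *Let $g:\mathbb C\to T$ be measurable, with $g(z)=\varphi(z/|z|)$ for $|z|\ge1$. Let $v_1,\dots,v_n\in W^{1,2}(\mathbb D)$ have total energy $\mathcal L$, with at most one nonzero gradient at almost every point. Assume that for every $e\in\mathbb C$ with $|e|\le s$ and almost every $z$,*
$$d(g(z),g(z+e))\le\int_{[z,z+e]\cap\mathbb D}\sum_j|dv_j|+Cm+CNs\,\mathbb 1\{[z,z+e]\not\subset\mathbb D\}.\tag{4.3}$$
*Then there are a random Lipschitz map $w\in\mathcal W$ and a random variable $\mathcal D\ge0$ with the following properties.*

*(a) $\langle\mathcal D\rangle^{1/2}\le\mathcal L^{1/2}+CN^{5/6}$, and $E(w)\le\mathcal D+CN^{5/3}$.*

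*(b) $\langle\|d(w,g)\|^2\rangle\le C(s^2\mathcal L+N^{5/3})$.*

*(c) $w$ is $CN$-Lipschitz on $\mathbb A=\{\rho_2<|z|<1\}$, and $\int_{\mathbb D\setminus\mathbb A}|\nabla w_a|^2\le C\mathcal D^{1/2}/s$ for every link $a$.*

*(d) $w$ takes values in $T'$ for $|z|\le\rho_3$. Along each radius, it moves at constant speed from $\Pi\varphi$ to $\varphi$ for $\rho_3\le|z|\le\rho_4$, and it equals $\varphi$ for $|z|\ge\rho_4$.*

### 4.4. The upper bound

Call the first and last links of the heavy chains the *skeleton*. Index by $j$ the heavy chains that have $k_j\ge2$ other links, which we call their *inner links*.

Almost surely under $\mathsf Q_\alpha$, the endpoints of the inner links of chain $j$ lie on a single component $\Omega_j$ of the complement of the skeleton curves. Indeed, a skeleton curve that separated some of these points would separate the two endpoints of a link. The components $\Omega_j$ are distinct. Let $\ell_j$ be the extremal distance of Section 3.3 for the inner links in $\Omega_j$, and set
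$$\mathcal L=\sum_j(k_j-1)^2\ell_j .$$

**The tail of $\mathcal L$.** Use (2.1) to remove all links other than the skeleton and the inner links above. Then draw the skeleton first, and apply Proposition 4.2 and (3.2) in each $\Omega_j$. All Poisson kernels are at most $CN^2$, and $\sum_jk_j^2\le Nm$. The mass of the skeleton measure is bounded by (2.1) as well. We obtain
$$\mathsf Q_\alpha[\mathcal L\ge t]\le\exp\Big(\frac{CN^{3/2}-\pi t}{\kappa}\Big)\qquad\text{for all }t\in\mathbb R.\tag{4.4}$$

**A deterministic lower bound on $\mathcal L$.** Map $\Omega_j$ conformally onto $(0,\ell_j)\times(0,1)$, sending the two arcs that define $\ell_j$ to the vertical sides. Let $v_j$ be $k_j-1$ times the second coordinate. Extend it to $\overline{\mathbb D}$ by the constants $0$ and $k_j-1$ on the two sides of $\Omega_j$. Then $v_j$ is continuous and belongs to $W^{1,2}(\mathbb D)$. The gradients of the $v_j$ have disjoint supports, and their total energy is $\mathcal L$.

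For $z,z'\in\overline{\mathbb D}$ off the curves, we claim that
$$d(U(z),U(z'))\le\sum_j|v_j(z)-v_j(z')|+Cm .\tag{4.5}$$
To see this, count the edges of the geodesic between $U(z)$ and $U(z')$. The light edges, the skeleton, and the chains with a single inner link contribute $O(m)$. So do the at most two chains whose domains contain $z$ or $z'$. Any other chain contributes either no inner links or all $k_j=|v_j(z)-v_j(z')|+1$ of them.

Let $g$ equal $U$ in $\mathbb D$ and $\varphi(z/|z|)$ outside. Splitting segments at the unit circle, we see that (4.5) implies (4.3). Choose $B=B(A)$ so that $BN^2\ge\mathcal E+\pi N^2$. If $\mathcal L\le BN^2$, then Lemma 4.4(a)–(b) and (3.1) give
$$c\|d(U,u)\|^2\le\langle E(w)\rangle-\mathcal E+CN^{5/3}\le\mathcal L-\mathcal E+CN^{11/6}.$$
If $\mathcal L>BN^2$, the inequality between the two outer terms holds trivially for $c\le1$, since $d\le N$.

Combining this with (4.4), we conclude that for all $t\ge0$,
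$$\mathsf Q_\alpha\big[\|d(U,u)\|^2\ge t\big]\le\exp\Big(\frac{CN^{11/6}-\pi\mathcal E-ct}{\kappa}\Big).\tag{4.6}$$

### 4.5. The lower bound

Apply Lemma 4.4 to $g=u$, with the coordinates $u_a$ as the functions $v_j$. Fix a realization with $\mathcal D\le\langle\mathcal D\rangle$. Then
$$E(w)\le\mathcal E+CN^{11/6},\qquad\sum_a\int_{\mathbb A}|\nabla w_a|^2\le CN^{5/3},\qquad\int_{\mathbb D\setminus\mathbb A}|\nabla w_a|^2\le CN^{4/3}.\tag{4.7}$$
For light links $a$, the last integral vanishes. We regard each light link as a chain of length one, so that the light links and the heavy chains partition $\alpha$.

**Walls and guards.** Let $a_1,\dots,a_k$ be one of these chains, listed away from the root. Each of the open sets
$$\{0<w_{a_1}<1/5\},\qquad\{4/5<w_{a_k}<1\}$$
meets $\partial\mathbb D$ in two arcs. By planar duality, it contains a cross cut joining them. Choose one cross cut in each set, and call them the *walls* of the chain. For a light link, we choose the level sets $\{w_a=1/10\}$ and $\{w_a=9/10\}$, which are cross cuts by Lemma 4.4(d).

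Let $\Omega$ be the region between the two walls. All walls are pairwise disjoint. The regions of different chains are therefore disjoint, except that the region of a heavy chain contains those of the light links attached to its interior vertices.

Add two guards $a_0$ and $a_{k+1}$ to the chain. Their endpoints are the boundary points where $\varphi_{a_1}=3/10$ and $\varphi_{a_k}=7/10$, respectively. Denote the extended chain by $\beta^+$.

We now draw the chains one after another, the light links first, and require each chain to stay between its walls. When a chain is drawn, let $\Omega'$ be the component of $\Omega$ minus the earlier curves that is adjacent to its marked points. Apply Lemma 4.3 to the chain and its first wall. Then apply it to the chain together with $a_0$, and the second wall. By the cascade construction, the mass of the required event at this step is at least $(CN^2)^{-2h}\mathcal Z_{\beta^+}(\Omega')$. Hence
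$$\mathcal Z_\alpha\ \ge\ (CN^2)^{-2hN}\prod_{\text{chains}}\ \inf_{\Omega'}\mathcal Z_{\beta^+}(\Omega').\tag{4.8}$$
By Proposition 4.2, we may replace each factor by $G(\Omega')$ at a total cost of $\exp(CN^{3/2}/\kappa)$. It remains to bound the two factors in (3.3).

**The reduced energy.** Let $R_{t_1,t_2}$ be the continuous function that equals $0$ below $t_1$, equals $1$ above $t_2$, and is affine in between. For the extended chain, set
$$f_0=R_{1/5,2/5}(w_{a_1}),\qquad f_{k+1}=R_{3/5,4/5}(w_{a_k}),$$
$$f_i=R_{2/5,3/5}(w_{a_i})\ \text{ for }i\in\{1,k\},\qquad f_i=w_{a_i}\ \text{ for }1<i<k .$$
Let $f=\sum_if_i$. Every $f_i$ is constant on each wall and on the region of each other light link. So on $\partial\Omega'$, the function $f$ has the boundary values of the harmonic function in (3.4), with one exception: each jump is replaced by a linear ramp of length between $\delta/5$ and $\delta$, centred at the marked point.

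Over each ramp, $\Omega'$ contains a square in logarithmic coordinates on which $f$ is radially constant. In that square, replace $f$ by a rescaled copy of a fixed function that has a jump at the marked point, is an affine function of the angle near that point, and agrees with $f$ on the other three sides. This adds at most $C$ to the reduced energy. The Dirichlet principle gives
$$-\mathcal M/\pi\le\int_{\mathbb D}|\nabla f|^2+Ck .$$

Sum this over the chains. The interior edges contribute exactly their energy. The end edges contribute at most $25$ times their energy, and only $O(m)$ of them are heavy. By (4.7),
$$-\frac1\pi\sum_{\text{chains}}\mathcal M\ \le\ E(w)+C\big(N^{5/3}+mN^{4/3}+N\big)\ \le\ \mathcal E+CN^{11/6}.\tag{4.9}$$

**The Poisson kernels.** If $\kappa\ge4$, the exponent $h-1/\kappa$ in (3.3) is non-positive, and the bound $H_{\Omega'}(a_i)\le CN^2$ suffices. For $\kappa<4$, we need a lower bound on these kernels.

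Let $\zeta$ be a radial cutoff, equal to $1$ for $|z|\le\rho_2$ and to $0$ for $|z|\ge\rho_3$, with $|\nabla\zeta|\le C/s$. For $0\le i\le k+1$, set $n_i=\min(i,k+1-i)+\frac12$ and
$$\hat f_i=(1-\zeta)f_i+\zeta\,R_{\,i+1/2-n_i,\;i+1/2+n_i}(f).$$
This function equals $f_i$ on the walls, near $\partial\mathbb D$, and in the regions of the light links. The previous argument, applied to the single link $a_i$, therefore gives
$$-\frac1\pi\log H_{\Omega'}(a_i)\le\int_{\mathbb D}|\nabla\hat f_i|^2+C\le C\Big(\int_{\mathbb A}|\nabla f_i|^2+\frac1{n_i^2}\sum_{|l-i|\le n_i}\int_{\mathbb D}|\nabla f_l|^2+\frac1s\Big).$$

Within one chain, $\sum_in_i^{-2}\le C$ and $\sum_in_i^{-1}\le C\log N$. Use the first bound for the energy inside $\mathbb A$ and the second for the energy outside it. Summing over all chains and using (4.7), we get
$$-\sum_{\text{chains}}\sum_i\log H_{\Omega'}(a_i)\le C\big(N^{5/3}+mN^{4/3}\log N+N/s\big)\le CN^{11/6}\log N .\tag{4.10}$$

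Since $|h-1/\kappa|\le2/\kappa$, equations (3.3) and (4.8)–(4.10) yield
$$\kappa\log\mathcal Z_\alpha\ \ge\ -\pi\mathcal E-CN^{11/6}\log N .\tag{4.11}$$

### 4.6. Finishing the proof of Theorem 4.1

Part (A) follows from (4.11) and from (4.6) with $t=0$. Dividing (4.6) by (4.11) gives part (B).

For part (C), equations (4.4) and (4.11) show that, for large $N$, we have $\mathcal L\le BN^2$ outside an event of probability $e^{-cN^2/\kappa}$. Assume this bound. Let $|z|\le1-\varepsilon$, and let $\rho>0$ satisfy $\sqrt\rho<\varepsilon/2$. By Cauchy–Schwarz in polar coordinates, some circle centred at $z$, of radius between $\rho$ and $\sqrt\rho$, satisfies
$$\oint\sum_j|dv_j|\le\frac{CN}{\sqrt{\log(1/\rho)}} .$$

The level sets $\{v_j=t\}$, $0<t<k_j-1$, are cross cuts of $\mathbb D$. So the oscillation of $v_j$ inside the circle is at most its oscillation on the circle. By (4.5), the oscillation of $U$ on $B(z,\rho)$ is then at most $CN/\sqrt{\log(1/\rho)}+Cm$. The oscillation of $u$ there is at most $C_\varepsilon N\rho$.

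Choose $\rho$ so that both are at most $\varepsilon N/3$ for large $N$. If $d(U(z),u(z))\ge\varepsilon N$, it follows that
$$\|d(U,u)\|^2\ge\pi\rho^2(\varepsilon N/3)^2 .$$
Part (B) now implies part (C). ∎

## 5. Application examples

### 5.1. Link pattern probabilities in lattice models

In several critical lattice models, the probability of the link pattern $\alpha$ is known to converge, as the mesh size tends to zero, to
$$p_\alpha=\frac{\omega_\alpha\mathcal Z_\alpha}{\sum_\beta\omega_\beta\mathcal Z_\beta},\qquad|\log\omega_\beta|\le CN .\tag{5.1}$$

| Model | $\kappa$ | Reference |
|---|---|---|
| Uniform spanning tree branches | $2$ | [KKP20, Kar20] |
| Ising interfaces | $3$ | [PW23] |
| FK-Ising interfaces | $16/3$ | [FPW24] |
| Site percolation on the triangular lattice | $6$ | see [FLPW24, Section 1.1] |

The same formula holds for the level lines of the continuum Gaussian free field, with $\kappa=4$ [PW19].

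**Corollary 5.1.** *Whenever (5.1) holds with $\kappa\in(0,6]$, and the marked points are as in Section 3.1, we have, uniformly over all link patterns,*
$$p_\alpha=\exp\Big(-\frac\pi\kappa\,\mathcal E+O\big(\kappa^{-1}N^{11/6}\log N\big)\Big).$$

*Proof.* There are at most $4^N$ link patterns, and their energies are non-negative. The dual tree of $\{\{1,2\},\{3,4\},\dots\}$ is a star. Contracting its boundary map to the centre within a layer of width $\delta$ shows that its energy is $O(N)$. By Theorem 4.1(A), the logarithm of the denominator in (5.1) is $O(\kappa^{-1}N^{11/6}\log N)$. Apply the theorem once more to the numerator. ∎

### 5.2. An explicit example with a branch point

If $\alpha$ is a chain, then $T$ is a segment and $u$ is the ordinary harmonic extension of $\varphi$. The simplest case beyond this is a tripod.

Let $3\mid N$. Divide $\mathbb D$ into three sectors along the rays where $\operatorname{Re}z^{3/2}=0$. Map each sector onto one leg of a tripod by $\frac N3|\operatorname{Re}z^{3/2}|$. This map is harmonic [Wol96], and its energy is $\pi N^2/6$.

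Place the marked points where its boundary values are midpoints of edges, and link them accordingly. The boundary map $\varphi$ is then within distance one of these boundary values. Interpolating between the two in a layer of width $1/N$ gives $\mathcal E=\pi N^2/6+O(N)$. In critical percolation, the probability of this link pattern is therefore
$$\exp\big(-\pi^2N^2/36+o(N^2)\big).$$

### 5.3. Real rational functions

As $\kappa\downarrow0$, the multiple SLE converges in probability, in the Hausdorff metric, to a deterministic collection of curves [PWa24]. In half-plane coordinates, these curves are the real locus in $\mathbb H$ of a real rational function of degree $N+1$ whose critical points are the marked points; see also [EG02]. Since Theorem 4.1 is uniform in $\kappa$, it also determines the large-degree limit of these loci.

**Corollary 5.2.** *For $N\ge N_\varepsilon$, the height function $U^0$ of this real locus satisfies $d(U^0,u)\le\varepsilon N$ on $\{|z|\le1-\varepsilon\}$.*

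*Proof.* Let $z$ lie off the real locus. Hausdorff convergence implies that $U(z)=U^0(z)$ with probability tending to one as $\kappa\downarrow0$. Now apply Theorem 4.1(C). ∎

## Appendix A. Proof of Lemma 4.4

Take the equilateral triangular grid of side $s$, translated by a uniform random vector. Define
$$\mathcal D=\frac1{\sqrt3}\sum d\big(\Pi g(p),\Pi g(p')\big)^2,$$
where the sum runs over the grid edges $pp'$ in $B(0,1+3s)$.

**The average of $\mathcal D$.** The grid has $2/(\sqrt3s^2)$ vertices per unit area. The squared derivatives of a function in the three grid directions sum to $\frac32$ times its squared gradient. By Cauchy–Schwarz along each edge, the first term of (4.3) alone would therefore give $\langle\mathcal D\rangle\le\mathcal L$.

There are $O(s^{-2})$ edges in the sum, and $O(s^{-1})$ of them are not contained in $\mathbb D$. As $\Pi$ is $1$-Lipschitz, Minkowski's inequality gives
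$$\langle\mathcal D\rangle^{1/2}\le\mathcal L^{1/2}+Cm/s+CNs^{1/2}\le\mathcal L^{1/2}+CN^{5/6}.$$

**Filling the triangles.** The values of $\Pi g$ at the corners of a grid triangle span a tripod in $T'$, with leg lengths $l_1,l_2,l_3\ge0$. Let $\lambda_1,\lambda_2,\lambda_3$ be barycentric coordinates on the triangle. At most one of the three affine functions
$$L_i=l_i\lambda_i-\sum_{j\ne i}l_j\lambda_j$$
is positive at any point. Where $L_i>0$, let $\tilde w$ be the point of leg $i$ at distance $L_i$ from the centre of the tripod. Elsewhere, let $\tilde w$ be the centre.

Along each side of the triangle, $\tilde w$ is a constant-speed geodesic, so the definitions on adjacent triangles agree. The increments of $L_1$ along the sides are $l_1+l_2$, $l_1+l_3$ and $|l_2-l_3|$, and similarly for $L_2$ and $L_3$. These are bounded by the distances between the corner values.

An affine function on an equilateral triangle has energy $1/(2\sqrt3)$ times the sum of its squared increments along the sides. Hence the energy of $\tilde w$ on $B(0,1+2s)$ is at most $\mathcal D$.

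If the tripod has diameter $D$, then each coordinate $\tilde w_a$ has energy at most $CD$ on the triangle. Indeed, its gradient is at most $CD/s$, its range is contained in $[0,1]$, and its intermediate level sets have length at most $s$. Summing over the triangles and using Cauchy–Schwarz gives the bound $C\mathcal D^{1/2}/s$ in (c).

**The boundary layers.** The triangles that meet the circle $|z|=1+2s$ have their corners outside $\mathbb D$. On this circle, $\tilde w$ is therefore $CN$-Lipschitz and within $CNs$ of $\Pi\varphi$. Redefine $\tilde w$ outside the circle, along each radius, as follows.

- For $1+2s\le|z|\le1+3s$, move at constant speed along the geodesic to $\Pi\varphi$.
- For $1+3s\le|z|\le1+4s$, move at constant speed along the geodesic from $\Pi\varphi$ to $\varphi$.
- For $1+4s\le|z|\le1+5s$, stay at $\varphi$.

Since $m\le Ns$, the map is $CN$-Lipschitz in these layers, and its energy there is at most $CN^2s=CN^{5/3}$. The map $w(z)=\tilde w((1+5s)z)$ satisfies (a), (c) and (d).

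**The distance to $g$.** For $z\in\mathbb D$, the point $\tilde w(z)$ lies in the convex hull of the three corner values of its triangle. Each corner has density at most $Cs^{-2}$ in $B(z,s)$. Squaring and integrating (4.3), and using $d(g,\Pi g)\le m$, we get
$$\langle\|d(\tilde w,g)\|^2\rangle\le C\big(s^2\mathcal L+m^2+N^2s^3\big).$$
Integration along radii gives $\|d(w,\tilde w)\|^2\le Cs^2E(w)$. Together with (a), these two bounds prove (b). ∎
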